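\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rn}[1]{\|#1\|_{\mathrm{row}}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\title{Quantitative Helly-type theorems via sparse approximation of zonotopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely supported probability measure on $\R^d$ with barycentre at the origin has at most $2d$ atoms whose convex hull contains the zonotope of the measure, shrunk by a factor $d^{o(1)}$. It follows that every John decomposition of the identity contains at most $2d$ vectors whose convex hull contains a ball of radius $d^{-1-o(1)}$ about the origin. This confirms a conjecture of Almendra-Hern\'andez, Ambrus and Kendall up to a subpolynomial factor. We also obtain a Helly-type theorem with $2d$ sets for the diameter in an arbitrary norm. The loss is $d^{o(1)}$ times the $1$-summing constant of the norm, which in the Euclidean case gives the optimal exponent $1/2$.
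\end{abstract}

\maketitle

\section{History and results}

B\'ar\'any, Katchalski and Pach \cite{BKP} showed that Helly's theorem survives when one asks about the size of an intersection, provided that $d+1$ is replaced by $2d$. If finitely many convex sets in $\R^d$ meet in a convex body $K$, then some $2d$ of them meet in a set whose volume and diameter are bounded in terms of $d$ and those of $K$. The facets of a cube show that fewer sets do not suffice. See \cite{BK} for a survey.

For the volume, the work of Nasz\'odi \cite{N16} and Brazitikos \cite{B17} was recently completed in \cite{BSS}, where the optimal ratio $(Cd)^{d/2}$ is obtained. Friedland \cite{F} has a functional version with $O(d)$ sets. For the diameter, the ratio conjectured in \cite{BKP} is $C\sqrt d$. The bounds $Cd^{11/2}$, $(2d)^3$ and $2d^2$ were proved in \cite{B18}, \cite{IN22} and \cite{AAK}, respectively. In the dual problem, the quantitative Steinitz theorem, Ivanov and Nasz\'odi \cite{IN24} obtained a radius of order $d^{-2}$ and showed that $d^{-1/2}$ cannot be beaten. We know of no better published exponents for $2d$ sets.

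Almendra-Hern\'andez, Ambrus and Kendall \cite[Conjecture 5]{AAK} proposed a sparse form of John's theorem: from the contact points of a body in John's position, one can pick $2d$ whose convex hull contains $(c/d)B^d$. Here $B^d$ is the Euclidean unit ball. The regular simplex shows that $c/d$ would be optimal, and their sparse approximation theorem gives the radius $1/(2d^3)$.

We determine the exponent in this conjecture, as a special case of a statement that involves no Euclidean structure. Throughout, $C$ denotes absolute constants, $d\ge3$ in the statements of this section, and
\[
 f(d)=\exp\bigl(C\sqrt{\log d\,\log\log d}\,\bigr)=d^{o(1)} .
\]

\begin{theorem}\label{thm:main}
Let $x_1,\dots,x_n\in\R^d$ and $\lambda_1,\dots,\lambda_n>0$ satisfy $\sum\lambda_i=1$ and $\sum\lambda_ix_i=0$. Then there is a set $\sigma\subseteq[n]$ with $|\sigma|\le2d$ such that
\[
 \sum_{i=1}^n[-\lambda_ix_i,\lambda_ix_i]\subseteq f(d)\conv\{x_i:i\in\sigma\}.
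\]
\end{theorem}

If $\sum\alpha_iu_i\otimes u_i=I$ for unit vectors $u_i$, then $\sum\alpha_i=d$, and the identity $x=\sum\alpha_i\langle x,u_i\rangle u_i$ shows that $B^d\subseteq\sum[-\alpha_iu_i,\alpha_iu_i]$. Taking $\lambda_i=\alpha_i/d$ gives the following.

\begin{corollary}\label{cor:john}
Let $u_1,\dots,u_n$ be unit vectors in $\R^d$, and let $\alpha_i>0$ satisfy $\sum\alpha_iu_i=0$ and $\sum\alpha_iu_i\otimes u_i=I$. Then some $\sigma\subseteq[n]$ with $|\sigma|\le2d$ satisfies
\[
 B^d\subseteq d\,f(d)\conv\{u_i:i\in\sigma\}.
\]
\end{corollary}

Next, suppose that $B^d\subseteq\conv Q$. Write each point of $\{\pm d^{-1/2}\}^d$ as a convex combination of points of $Q$, and average these representations. By Khintchine's inequality, the zonotope of the resulting measure contains $(2d)^{-1/2}B^d$.

\begin{corollary}\label{cor:steinitz}
If $Q\subset\R^d$ and $B^d\subseteq\conv Q$, then at most $2d$ points of $Q$ have a convex hull $Q'$ with $B^d\subseteq\sqrt{2d}\,f(d)\,Q'$.
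\end{corollary}

For a normed space $X=(\R^d,\|\cdot\|)$, let $\pi_1(X)$ be its $1$-summing constant. By Pietsch's theorem \cite{TJ}, this is the least $\pi$ for which some probability measure on the dual unit ball satisfies $\|y\|\le\pi\int|\varphi(y)|\,d\varphi$ for all $y$. It is at most $\sqrt{2d}$ for $\ell_1^d$ and $\ell_2^d$.

\begin{theorem}\label{thm:helly}
Let $K_1,\dots,K_n$ be closed convex sets in $X=(\R^d,\|\cdot\|)$ whose intersection $K$ is a convex body with John ellipsoid $z+\mathcal E$, where $\mathcal E=-\mathcal E$. Then there is $\sigma\subseteq[n]$ with $|\sigma|\le2d$ such that $K_\sigma=\bigcap_{i\in\sigma}K_i$ satisfies
\[
 K_\sigma\subseteq z+2d\,f(d)\,\mathcal E
 \quad\text{and}\quad
 \diam_XK_\sigma\le8\,\pi_1(X)f(d)\diam_XK .
\]
\end{theorem}

Our method does not remove the factor $f(d)$, so we do not prove the conjectures of \cite{AAK} and \cite{BKP} with an absolute constant. Both would follow from the next statement.

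\begin{conjecture}\label{conj}
Theorem~\ref{thm:main} holds with an absolute constant in place of $f(d)$.
\end{conjecture}

The difficulty lies in the exact count $2d$. When more points are allowed, one can use sparsification, as in \cite{B17b,DS,F}. For zonotopes, see Talagrand \cite{T} and the linear-size sparsifiers of Reis and Rothvoss \cite{RR}. From \cite{AAK} we take the idea of balancing a basis of maximal volume by Carath\'eodory's theorem. Lemma~\ref{lem:sample} adapts Talagrand's sampling argument, and Claim~\ref{cl:pair} projects a Gaussian vector onto a polyhedron, as in Rothvoss's work on discrepancy \cite{R}.

\section{Proofs}

A \emph{family} $G=(g_1,\dots,g_n)$ of vectors is identified with the matrix having these columns. We write $Z(G)=\sum[-g_i,g_i]$ and $G_t=(t_1g_1,\dots,t_ng_n)$, and $\one$ is the all-ones vector. The family is \emph{balanced} if $G\one=0$. The largest Euclidean length of a row of a matrix $Y$ is denoted by $\rn Y$. Put $\ell=2+\log d$.

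\subsection*{Three tools}
The first lemma is the partial colouring theorem of Lovett and Meka \cite{LM}. We start it at the origin, give the equations of $H$ threshold zero, let the error parameter tend to zero, and change the sign of $z$ if necessary.

\begin{lemma}\label{lem:LM}
Let $Y$ be a $D\times n$ matrix with $\rn Y\le1$ and $n\ge32$, and let $H\subseteq\R^n$ be a subspace of codimension at most $n/32$. Then some $z\in H\cap[-1,1]^n$ has at least $n/4$ coordinates equal to $-1$ and satisfies $\|Yz\|_\infty\le C\sqrt{\log(2+D)}$.
\end{lemma}

\begin{lemma}\label{lem:sample}
Let $G$ and $A$ be families of $n$ and $D$ vectors, with $G=AY+L$, $\rn Y\le1$ and $\rank L\le j$, where $j\ge1$. Let $c\in[0,\infty)^n$, $\Lambda=\log(3+n+D)$ and $q\ge Cj\Lambda$. Then there is $t\in[0,\infty)^n$ with at most $q$ nonzero coordinates such that $\langle c,t\rangle\le5\langle c,\one\rangle$ and, with $\Theta=C\Lambda(1+n/q)^3$,
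\[
 Gt-G\one\in\Theta Z(A),\qquad Z(G)\subseteq4Z(G_t)+\Theta Z(A).
\]
\end{lemma}

\begin{proof}
Write $L=FK$, where the columns $k_i$ of $K$ span $\R^r$ and $r=\rank L$. We use a regularised Lewis position \cite{L}. Maximise $\log\det B-\sum_i(|Bk_i|^2+j^2/n^2)^{1/2}$ over matrices $B$ of positive determinant, and replace $k_i$ by $Bk_i$. By the first-order condition, the numbers $w_i=(|k_i|^2+j^2/n^2)^{1/2}$ satisfy
\[
 \sum_i\frac{k_i\otimes k_i}{w_i}=I_r,\qquad\sum_iw_i\le2j .
\]
Let $p_i=\min\{1,qw_i/(16j)\}$. Let $\xi_i$ be independent, equal to $1/p_i$ with probability $p_i$ and to $0$ otherwise. Let $\zeta$ be either $\xi-\one$ or $(\varepsilon_i\xi_i\,1_{p_i<1})_i$, where the $\varepsilon_i$ are independent random signs.

Put $\omega_i=\langle k_i/w_i,K\zeta\rangle$. Then $K\omega=K\zeta$, and hence
\[
 G\zeta=G\omega+AY(\zeta-\omega).
\]
For $|z|\le1$, the variable $\langle z,K\zeta\rangle$ is a sum of independent centred terms. Each term is at most $16j/q$ in absolute value, and the total variance is at most $16j/q$. Moreover, $|k_i/w_i|\le1$, $|\sum_iY_{ai}k_i/w_i|\le\sqrt{n/j}$ and $1/p_i\le1+16n/q$. Bernstein's inequality therefore gives
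\[
 \E\|\omega\|_\infty\le C\sqrt{j\Lambda/q}\le\tfrac1{400},\qquad
 \E\|Y(\zeta-\omega)\|_\infty\le\tfrac12\Theta_0,
\]
where $\Theta_0=C\Lambda(1+n/q)$. Thus $\E\|G\zeta\|_{\mathcal B}\le1$ for the gauge of $\mathcal B=\frac1{200}Z(G)+\Theta_0Z(A)$. By symmetrisation and the contraction principle \cite[Theorem 4.12]{LT},
\[
 \E\sup_{x\in\mathcal B^\circ}\Bigl|\sum_i(\xi_i-1)|\langle g_i,x\rangle|\Bigr|\le4 .
\]

By Markov's inequality, some outcome has at most $q/2$ nonzero $\xi_i$, satisfies $\langle c,\xi\rangle\le8\langle c,\one\rangle$ and $G(\xi-\one)\in8\mathcal B$, and makes the last supremum at most $32$. For this outcome,
\[
 Z(G)\subseteq2Z(G_\xi)+64\Theta_0Z(A),
\]
and there is $\rho\in[0,2]^n$ with $G(\xi+\rho)-2G\one\in8\Theta_0Z(A)$.

While $\rho$ has more than $q/2$ nonzero coordinates, use Lemma~\ref{lem:LM} on its support to replace $\rho_i$ by $\rho_i(1+z_i)$, keeping $L\rho$ and $\langle c,\rho\rangle$ fixed. Each step removes a quarter of the support and at most doubles the coordinates. So $Y\rho$ changes in total by at most $C\sqrt\Lambda(1+n/q)^3$ in the sup norm. Take $t=(\xi+\rho)/2$ with the final $\rho$.
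\end{proof}

We shall measure matrices modulo small rank. For $j\ge0$, let $\|W\|_j$ be the least $\tau$ with the following property: for every matrix $Y$ with $\rn Y\le1$, of any width, we can write
\[
 WY=Y'+L\quad\text{with}\quad\rn{Y'}\le\tau,\quad\rank L\le j .
\]
Directly from the definition,
\[
 \|W+W'\|_{j+k}\le\|W\|_j+\|W'\|_k,\qquad\|WW'\|_{j+k}\le\|W\|_j\|W'\|_k .
\]
Passing to a submatrix does not increase $\|W\|_j$, and $\|W\|_0$ is at most the largest $\ell_1$ norm of a row. Taking $Y=I$ shows that $W$ is the sum of a matrix of rank at most $j$ and a matrix whose rows have length at most $\|W\|_j$.

\begin{lemma}\label{lem:norm}
Let $W$ have $n$ columns.
\begin{enumerate}
\item[(i)] If $\rank(W-W_1)\le j$, then $\|W\|_{j+k}\le\rn{W_1}\sqrt{n/k}$ for $k>0$.
\item[(ii)] If all minors of $W$ have absolute value at most $1$, then $\|W\|_{2j}\le2n/j$ for integers $j\ge1$.
\item[(iii)] If $W$ is diagonal, then at most $4j/3$ of its entries exceed $2\|W\|_j$ in absolute value.
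\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\rn Y\le1$, then at most $k$ singular values of $Y$ exceed $\sqrt{n/k}$.

(ii) Choose $j$ rows greedily, each as far as possible from the span of the previous ones. If some row is at distance $\tau$ from the span of all of them, then their Gram determinant is at least $\tau^{2j}$. By the Cauchy--Binet formula it is at most $\binom nj$. So $\tau\le\sqrt{en/j}$, and (i) applies.

(iii) If there are $u$ such entries, then $I_u=Y+L$ with $\rn Y\le1/2$ and $\rank L\le j$. Since $Y$ is the identity on $\ker L$, we get $u-j\le\|Y\|_{\rm HS}^2\le u/4$.
\end{proof}

\subsection*{The reduction step}
Let $S$ be a family whose members carry nonnegative \emph{costs}. A \emph{weighted family} is a list of nonnegative multiples of members of $S$. Its cost is computed linearly, and its \emph{support} is the set of members that occur with a positive coefficient. Merging multiples of the same member changes neither the sum, nor the cost, nor the zonotope.

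\begin{proposition}\label{prop}
For every $C_0$ there is $b$ with the following property. Let $S$ be a balanced family of cost $1$ spanning $\R^d$, with $2d<|S|\le C_0d^2$, and let $N\ge\ell$. Then there is a balanced weighted family $S'$ with $Z(S)\subseteq Z(S')$ such that one of the following holds:
\begin{enumerate}
\item[(a)] its support has size at most $2d$, and its cost is at most $N^b$;
\item[(b)] its support has size at most $2d+(|S|-2d)/N$, and its cost is at most $\ell^b$.
\end{enumerate}
\end{proposition}

Here is the idea. If (a) fails, then no inexpensive, well-conditioned balanced family can use noticeably fewer than $2d$ members. This forces the surplus members of $S$ to be nearly parallel to the axes of a cross-polytope, up to an error of small rank. Nearly parallel members can be merged, which gives (b).

Suppose that for every $\nu=1,2,\dots$ there is a counterexample $(d,S,N)$ with $b=\nu$. From now on all objects depend on $\nu$, and statements refer to large $\nu$. Put
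\[
 m=\max\{|S|-2d,\ \lceil N^{\nu/3}\rceil\}.
\]
Choose $d$ members of $S$ with maximal absolute determinant, and change coordinates so that they form the identity matrix $A=I$. Then all minors of $S$ have absolute value at most $1$.

A number is \emph{moderate} if it is at most $N^{O(1)}$. A number $\eta\ge0$ is \emph{negligible} if $\eta N^a\to0$ for every fixed $a$. The word \emph{few} means a negligible multiple of $m$. A matrix $W$ is
\begin{itemize}
\item \emph{negligible} if $\|W\|_{\eta m}\le\eta$ for some negligible $\eta$;
\item \emph{tame} if $\|W\|_{\eta m}\le\ell^{O(1)}$ for some negligible $\eta$;
\item \emph{moderate} if $\|W\|_{m/N^a}$ is moderate for every fixed $a$.
\end{itemize}
We write $W\equiv W'$ if $\rank(W-W')$ is few, and $W\approx W'$ if $W-W'$ is negligible. The relation $\equiv$ survives multiplication by any matrix, and $\approx$ survives multiplication by a moderate one. By Lemma~\ref{lem:norm}(ii), every subfamily of $S$ with $O(m)$ members is moderate.

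We use two standard principles. First, a construction that works for every fixed exponent $a$ and large $\nu$ also works for some $a=a(\nu)\to\infty$. Second, if a quantity is negligible for every sequence of choices, then it is negligible uniformly over the choices, since we may make the worst choice for each $\nu$.

A $d\times d$ matrix $U$ is \emph{regular} if it is moderate and $UU^*\equiv I$ for some moderate $d\times d$ matrix $U^*$. (The star does not denote the transpose.) Then $U^*U\equiv I$ too, because $I-UU^*$ and $I-U^*U$ have equal rank. A \emph{pair} $(U,V)$ consists of two weighted families with $d$ columns each, zero columns allowed, such that $U$ is regular and $U\cup V$ is balanced and of moderate cost.

\begin{claim}\label{cl:save}
Let $H$ be a balanced weighted family of moderate cost, containing a subfamily $U$ with $UU^*\equiv I$ for a moderate $U^*$.
\begin{enumerate}
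\item[(i)] Let $R\subseteq S$ have $O(m)$ members, and let $q=\lceil m/N^a\rceil$ with $a$ fixed. Then there is a balanced weighted family $S'$ of moderate cost with $Z(S)\subseteq4Z(S')$. It consists of $S\setminus R$, multiples of at most $q$ members of $R$, and the members of $H$ with coefficients at least $1$.
\item[(ii)] The size of the support of $H$ is at least $2d$ minus few.
\end{enumerate}
\end{claim}

\begin{proof}
(i) We have $R\equiv U(U^*R)$, and $U^*R$ is moderate. So Lemma~\ref{lem:sample} applies to $R$ and a moderate multiple of $U$. It gives $t$ and a moderate $\Theta\ge1$ with $Rt-R\one=Uy$, $\|y\|_\infty\le\Theta$ and $Z(R)\subseteq4Z(R_t)+\Theta Z(U)$. Take $S\setminus R$, $R_t$ and $2\Theta H$, and lower the coefficients of $U$ by $y$.

(ii) Otherwise, along a subsequence and for some fixed $a$, the support has size at most $2d-q$. Apply (i) with $R$ consisting of $m+q$ members outside the support, or of all of them if there are fewer. Then $4S'$ satisfies (a), a contradiction.
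\end{proof}

\begin{claim}\label{cl:pair}
There is $T=C\sqrt\ell$ such that every pair satisfies $U\equiv VP'$ and $V\equiv UP$, with $\|P\|_j,\|P'\|_j\le T$ and $j$ few. In particular, $V$ is regular and $(V,U)$ is a pair.
\end{claim}

\begin{proof}
A basic solution of a linear program replaces $V$ by linearly independent multiples of its members, with the same sum and no larger cost. By Claim~\ref{cl:save}(ii), $r=d-\rank V$ is therefore few. Let $V_0$ be a maximal independent subfamily of $V$, let $V_0^+$ be a left inverse of it, and put $W=V_0^+U$. Then $\rank(U-V_0W)\le r$.

Consider the balanced families obtained from $U\cup V$ by giving the columns of $U$ coefficients in $[\frac12,\frac32]$ and those of $V_0$ coefficients in $[0,2]$. Let $s$ be the largest number of zero coefficients that can occur. By Claim~\ref{cl:save}(ii), $s$ is few.

Fix $Y$ with $\rn Y\le1$. Work in the subspace $\mathcal H=\ker((U-V_0W)Y)$, which has codimension at most $r$. Let $\pi$ be the metric projection of $\mathcal H$ onto the polyhedron
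\[
 \{g\in\mathcal H:\|WYg\|_\infty\le1\}.
\]
Let $\gamma$ be a standard Gaussian vector in $\mathcal H$, and put $g=\pi(2\gamma/T)$. The map $\pi$ is odd and $1$-Lipschitz. So, by Gaussian concentration, $\|Yg\|_\infty\le\frac12$ with probability at least $1-1/d$. On this event, both choices of sign in the coefficients $\one\pm Yg$ on $U$ and $\one\mp WYg$ on $V_0$ give balanced families. Hence at most $2s$ constraints are tight at $g$.

Almost everywhere, $\nabla\pi$ is the orthogonal projection onto the direction space of the minimal face containing the image point. Thus $J=\E\nabla\pi(2\gamma/T)$ satisfies $0\preceq J\preceq I$ and $\operatorname{tr}(I-J)\le2s+1$. If $w$ is a row of $WY$, restricted to $\mathcal H$, then Gaussian integration by parts gives
\[
 |Jw|=\tfrac T2\,\bigl|\E\langle w,g\rangle\gamma\bigr|\le\tfrac T2,
\]
because $|\langle w,g\rangle|\le1$. At most $4s+2$ eigenvalues of $J$ are below $\frac12$. On the span of the other eigenvectors, the rows of $WY$ have length at most $T$. So $\|W\|_{r+4s+2}\le T$, and padding $W$ with zero rows gives $P'$.

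Now $V(P'U^*)\equiv I$, with $P'U^*$ moderate. This is the only property of $U$ that we used, so the same argument with the roles exchanged gives $P$.
\end{proof}

Below, $E$ and $F$ denote coordinate projections, and $E_\eta=E+\eta(I-E)$. We next apply Claim~\ref{cl:pair} to bases in which some columns have been made very short.

\begin{claim}\label{cl:test}
Let $(U,V)$ be a pair, and let $U'$ be a regular matrix each of whose columns is a column of $U$ or a member of $S$. For every $E$ there are a negligible $\eta>0$, nonnegative diagonal matrices $\Delta,\Delta'$ and tame $P,P'$ such that $H=[V\Delta,\ U\Delta']$ satisfies
\[
 H\equiv U'E_\eta P,\qquad U'E_\eta\equiv HP'.
\]
If $U'=U$, we may take $\Delta'=0$.
\end{claim}

\begin{proof}
Fix $a$ and put $\eta=N^{-a}$. Let $R$ be the set of members of $S$ outside the supports of $U$, $V$ and $U'$. By Claim~\ref{cl:save}(ii), $|R|=O(m)$. By Claim~\ref{cl:save}(i), there is a balanced weighted family of moderate cost that contains $U'$ and uses at most $\lceil m/N^a\rceil$ members of $R$.

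Subtract $U'E_\eta$ from this family. Replace the rest by a linearly independent family $H$ of multiples of its members, with the same sum and no larger cost. After padding, $(U'E_\eta,H)$ is a pair, and Claim~\ref{cl:pair} applies. By Claim~\ref{cl:save}(ii), few columns of $H$ belong to the support of $U'$. Delete these columns and those coming from $R$. This adds at most $O(m/N^a)$ to the ranks of the errors, and leaves only multiples of columns of $U$ and $V$. The bound $T$ does not depend on $a$, so we may let $a\to\infty$ slowly.
\end{proof}

\begin{claim}\label{cl:split}
Let $(U,V)$ be a pair and $\Gamma=U^*V$. For every $E$ there is $F$ with $E\Gamma\approx\Gamma F$.
\end{claim}

\begin{proof}
The matrix $\Gamma$ is regular, with $\Gamma^*=V^*U$. Claim~\ref{cl:test} with $U'=U$ gives
\[
 \Gamma\Delta\equiv E_\eta P,\qquad\Gamma^*E_\eta\equiv\Delta P'.
\]
Let $F$ project onto the coordinates where $\Delta_{ii}\ge\sqrt\eta$. Then
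\[
 (I-E)\Gamma F\equiv\eta(I-E)P\Delta^{-1}F\approx0,\qquad
 (I-F)\Gamma^*E\equiv(I-F)\Delta P'E\approx0,
\]
where $\Delta$ is inverted only on the range of $F$. So $\Pi=\Gamma^*E\Gamma$ satisfies $\Pi F\approx F$ and $(I-F)\Pi\approx0$.

The same argument for $I-E$ gives a coordinate projection $F'$ with $\Pi F'\approx0$ and $(I-F')(I-\Pi)\approx0$. Since $F$ and $F'$ commute, we obtain $(I-F)(I-F')\approx0$. Therefore $\Pi(I-F)\approx\Pi F'(I-F)\approx0$, and so $\Pi\approx F$. Multiplying by $\Gamma$ gives the claim.
\end{proof}

\begin{claim}\label{cl:group}
Let $(U,V)$ be a pair, let $X\subseteq S$ have $O(m)$ members, and put $W=U^*X$. Suppose that some $|X|$ rows of $W$ form an invertible matrix $M$ with moderate inverse. Then the other rows of $W$ form a negligible matrix.
\end{claim}

\begin{proof}
Let $E$ project onto the indices of the rows of $M$. Let $\bar W$ be the $d\times d$ matrix with $W$ in the columns having these indices, and zeros elsewhere. Replace the corresponding columns of $U$ by $X$, and call the result $U'$. Then $U'\equiv U(I-E+\bar W)$. The second factor is block triangular with diagonal blocks $M$ and $I$, so $U'$ is regular.

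Apply Claim~\ref{cl:test}, and put $\widehat H=U^*H$. Then
\[
 [\Gamma\Delta,\ \Delta']\equiv\widehat H\approx\bar WP,\qquad\bar W\equiv\widehat HP'E .
\]
In particular $\Gamma\Delta$ is moderate, and hence so is $\Delta$. By Claim~\ref{cl:split}, and since diagonal matrices commute, $E\widehat H\approx\widehat HF$ for some coordinate projection $F$. Consequently $E\bar WP(I-F)\approx0$. Multiplying by $M^{-1}$ gives $EP(I-F)\approx0$. As $\bar W=\bar WE$, it follows that
\[
 (I-E)\widehat H\approx\widehat H(I-F)\approx\bar WP(I-F)\approx0 .
\]
Thus $(I-E)\bar W\approx0$.
\end{proof}

Call a matrix \emph{monomial} if each column has at most one nonzero entry.

\begin{claim}\label{cl:mono}
Let $(U,V)$ be a pair, and let $X\subseteq S$ have $O(m)$ members. Then $X\approx UW^0$ for a monomial matrix $W^0$.
\end{claim}

\begin{proof}
Put $W=U^*X$ and $n=|X|$. We first show that for every $E$ there is $F$ with $EW\approx WF$.

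Fix $a$, and let $r=\lceil m/N^a\rceil$ and $\epsilon=N^{-3a}$. Choose a square submatrix $M$ of $EW$, possibly empty, that maximises $|\det M|\,\epsilon^{-\operatorname{size}M}$. By maximality and Jacobi's formula, all minors of $\epsilon M^{-1}$ are at most $1$ in absolute value. The same holds for $\epsilon^{-1}$ times the Schur complement of $M$. So, by Lemma~\ref{lem:norm}(ii), $M^{-1}$ is moderate.

If $M$ has size greater than $r$, remove its columns and repeat. By Claim~\ref{cl:group}, the removed columns of $W$ are negligible outside the rows of $M$. This happens $O(N^a)$ times. When $M$ has size at most $r$, stop. By Lemma~\ref{lem:norm}(ii), the remaining columns of $EW$ then have $\|\cdot\|_{3r}$ at most $O(N^{-2a})$.

Let $F$ project onto the removed columns, and let $E_0$ project onto the at most $n$ rows used by their submatrices $M$. Letting $a\to\infty$ slowly, we obtain
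\[
 EW\approx EWF\approx E_0WF\approx WF .
\]
Taking $E=I$ also shows that $W$ is negligible outside some $n$ rows. Let $W_1$ be the submatrix formed by those rows. For every diagonal sign matrix $\varepsilon$ there is now a diagonal sign matrix $\delta=\delta(\varepsilon)$ with $\varepsilon W_1\delta\approx W_1$, uniformly in $\varepsilon$.

For matrices with $O(m)$ rows and columns, Lemma~\ref{lem:norm}(i) shows that being negligible means that all but few singular values are negligible. Likewise, for each fixed $a$, all but $m/N^a$ singular values of $W_1$ are moderate. For fixed $c$, put $p=N^c$ and
\[
 \phi(W_1)=W_1(I+W_1^{\mathsf T}W_1/p^2)^{-1}.
\]
This matrix has operator norm at most $p$. It is the off-diagonal block of
\[
 p^2\operatorname{Re}(\widetilde W_1-ip)^{-1},\qquad
 \widetilde W_1=\begin{pmatrix}0&W_1\\W_1^{\mathsf T}&0\end{pmatrix}.
\]
By the resolvent identity, changing $W_1$ by a matrix of operator norm $\eta$ plus one of rank $j$ changes $\phi(W_1)$ by a matrix of operator norm at most $\eta$ plus one of rank at most $4j$. Since $\phi(\varepsilon W_1\delta)=\varepsilon\phi(W_1)\delta$, we conclude that $\|\varepsilon\phi(W_1)\delta-\phi(W_1)\|_{\rm HS}^2$ is few. Averaging over uniformly random $\varepsilon$ shows that
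\[
 \sum_{i,x}\phi(W_1)_{ix}^2\;\mathbb P(\varepsilon_i\ne\delta_x)\quad\text{is few.}
\]
Two distinct signs $\varepsilon_i$ differ with probability $\frac12$. So for each column $x$, at most one $i$ has $\mathbb P(\varepsilon_i\ne\delta_x)<\frac14$. Hence $\phi(W_1)$ differs from a monomial matrix by a matrix whose squared Hilbert--Schmidt norm is few, and such a matrix is negligible.

Finally, let $c\to\infty$ slowly. A singular value $s$ of $W_1$ corresponds to a singular value of $W_1-\phi(W_1)$ that is at most $s^3/p^2$. So $W_1\approx\phi(W_1)$. As $X\equiv UW$, the claim follows.
\end{proof}

We can now merge nearly parallel members.

\begin{claim}\label{cl:good}
We have $m=|S|-2d$, and there is a pair $(U,V)$ of cost at most $1$ such that $S\equiv UP$ for a tame $P$.
\end{claim}

\begin{proof}
Take a cheapest basic representation of $-A\one$ as a nonnegative combination of $S\setminus A$. It gives a pair $(A,B)$ of cost at most $1$. By Claim~\ref{cl:pair}, $B$ is tame, and $P'B\equiv I$ for some $P'$ with $\|P'\|_j\le T$ and $j$ few.

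Let $X$ be the set of members of $S$ whose coefficient in $A\cup B$ is less than $1/(40T)$. Suppose that $m$ of them have a positive coefficient, and let $B_1$ be the family of these members, taken with coefficient $1$. Lemma~\ref{lem:norm}(ii) gives $\|B_1\|_{m/4}\le20$. Up to an error of few rank, $P'B_1$ contains an $m\times m$ diagonal submatrix with entries greater than $40T$. This contradicts Lemma~\ref{lem:norm}(iii). Together with Claim~\ref{cl:save}(ii), this shows that $|X|\le3m$.

Each member of $S$ lies in $Z(A)$, so $Z(S)\subseteq(40T+3m)Z(A\cup B)$. If $m=\lceil N^{\nu/3}\rceil$, this gives (a). Hence $m=|S|-2d$.

By Claim~\ref{cl:mono}, $X\approx W^0$ with $W^0$ monomial. Write its columns as $\beta_xe_{i(x)}$. Choose a negligible $\epsilon>0$ such that $(X-W^0)/\epsilon$ is still negligible, and replace each $\beta_x$ with $|\beta_x|<\epsilon$ by zero. By Lemma~\ref{lem:norm}(ii), we still have $X\approx W^0$.

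Let the \emph{cluster} $\mathcal K_i$ consist of $e_i\in A$, for which we set $\beta=1$, and of all $x\in X$ with $i(x)=i$ and $\beta_x\ne0$. Each $y\in\mathcal K_i$ has the form $y=\beta_y(e_i+g_y)$. The $O(m)$ nonzero vectors $g_y$ form a negligible matrix. Put
\[
 \mu_i=\sum_{y\in\mathcal K_i}|\beta_y|\ge1,\qquad D=\diag(\mu_i).
\]
The matrix $D$ is moderate, because $W^0$ is.

Minimise the cost of $S_t$ over $t\ge0$, subject to the $2d$ equations
\[
 St=0,\qquad\sum_{y\in\mathcal K_i}t_y|\beta_y|=\mu_i\quad(i\in[d]).
\]
Since $t=\one$ is feasible, there is a solution of cost at most $1$ with at most $2d$ nonzero coordinates. Form $U$ by taking from each cluster a vector $t_yy$ for which $t_y|\beta_y|$ is largest. Let $V$ consist of the other nonzero vectors of $S_t$.

We need a fact about inverses. If $\Xi$ is a negligible $d\times d$ matrix with $O(m)$ nonzero columns, then $(I+\Xi)(I+\Xi')\equiv I$ for some negligible $\Xi'$. Indeed, write $\Xi=\bar\Xi J$, where $J$ is the restriction to the indices of these columns. After changing $\bar\Xi$ by a matrix of few rank, $\rn{\bar\Xi}$ is negligible and $J\bar\Xi$ has operator norm at most $\frac12$. Then $\Xi'=-\bar\Xi(I+J\bar\Xi)^{-1}J$ works, by Lemma~\ref{lem:norm}(i).

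We have $U=(I+\Xi_1)D_1$, where $\Xi_1$ is as above and $D_1$ is diagonal with $\mu_i/|\mathcal K_i|\le|(D_1)_{ii}|\le\mu_i$. At most $3m/N^a$ clusters have more than $N^a+1$ members. So $D_1$ and $D_1^{-1}$ are moderate, and $(U,V)$ is a pair.

Next, add up the vectors $\operatorname{sign}(\beta_y)t_yy$ in each cluster. This gives $[U,V]Q=(I+\Xi_2)D$, where $\|Q\|_0\le1$ and $\Xi_2$ is as above. Hence
\[
 D\equiv[U,V]\,Q\,(I+D^{-1}\Xi_2'D).
\]
The last factor is tame. By Claim~\ref{cl:pair}, $D\equiv UP_0$ with $P_0$ tame.

It remains to see that $D^{-1}S$ is tame. The rows of $D^{-1}W^0$ have $\ell_1$ norm at most $1$, so $D^{-1}X$ is tame. The members of $S\setminus X$ are columns of the tame matrix $[A,B]$, multiplied by factors at most $40T$.
\end{proof}

Fix the pair of Claim~\ref{cl:good}, and let $R$ be the set of members of $S$ outside its support. By Claim~\ref{cl:save}(ii), $|R|\le2m$.

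\begin{claim}\label{cl:anti}
There is a nonnegative matrix $\Omega$, with row sums at most $\Lambda_0=\ell^{O(1)}$, such that $R+[U,V]\Omega\approx0$.
\end{claim}

\begin{proof}
By Claim~\ref{cl:mono}, $R\approx UW^0\approx VW^1$ with monomial $W^0$ and $W^1$. Both are tame, by Claims~\ref{cl:good} and~\ref{cl:pair}. The diagonal matrix of the $\ell_1$ norms of the rows of $W^0$ has the form $W^0Q$ with $\|Q\|_0\le1$, and likewise for $W^1$. By Lemma~\ref{lem:norm}(iii), after setting few rows to zero we may assume that all these norms are at most $\Lambda_0=\ell^{O(1)}$.

If the column of $W^0$ or $W^1$ indexed by $x$ is nonpositive, use its negative as the corresponding part of the column of $\Omega$. Let $R_+$ be the set of the other members $x$, and give them zero columns. It suffices to prove that $R_+\approx0$.

For $x\in R_+$, the columns of $UW^0$ and $VW^1$ are $\beta_xu_{i(x)}$ and $\beta'_xv_{k(x)}$, with $\beta_x,\beta'_x>0$. Fix $c$, and choose a maximal set $R'\subseteq R_+$ on which $i(\cdot)$ and $k(\cdot)$ are injective and $\beta_x,\beta'_x\ge N^{-3c}$. Every other member of $R_+$ shares an index with a member of $R'$, or has a coefficient below $N^{-3c}$. So if $|R'|$ is few for every fixed $c$, then $R_+\approx0$ by Lemma~\ref{lem:norm}(ii) and the moderateness of $U$ and $V$.

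Suppose instead that $|R'|\ge m/N^{O(1)}$ along a subsequence. After discarding half of $R'$ and possibly exchanging $U$ and $V$, we may assume that $\gamma_x=\beta'_x/\beta_x\le1$ on $R'$. The vectors $u_{i(x)}-\gamma_xv_{k(x)}$ form a negligible matrix. By Lemma~\ref{lem:LM}, there is $z\in[-1,1]^{R'}$ with at least a quarter of its coordinates equal to $-1$ and
\[
 \sum_xz_x(u_{i(x)}-\gamma_xv_{k(x)})=Uy,\qquad\|y\|_\infty\text{ negligible}.
\]
Put $\theta=1/(10T)$. Add $1-2\theta$ times this linear relation to $U\one+V\one=0$. We obtain a pair $(U\Delta,V\Delta')$, where the diagonal matrices $\Delta,\Delta'$ have entries in $[\theta,3]$.

By Claim~\ref{cl:pair}, $\|\Delta^{-1}U^*V\Delta'\|_j\le T$ with $j$ few. Restrict this matrix to the rows $i(x)$ and columns $k(x)$ with $z_x=-1$. Up to a negligible error, the result is diagonal, with entries
\[
 \frac{\Delta'_{k(x)}}{\gamma_x\Delta_{i(x)}}\ge\frac1{3\theta}>3T .
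\]
By Lemma~\ref{lem:norm}(iii), there are few such entries, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Let $G=R+[U,V]\Omega$. Each column of $G$ is the sum of a member of $R$ and a nonnegative combination of columns of $U$ and $V$. Give it the cost of this combination. The total cost of $G$ is at most $1+\Lambda_0$.

Since $G$ is negligible, $G=(\eta U)Y+L$ with $\eta$ negligible, $\rn Y\le1$ and $\rank L$ few. Apply Lemma~\ref{lem:sample} with $q=\lfloor m/N\rfloor$. The factor $\Theta$ is moderate, so $\Theta\eta\le1$, and we get $t$ with
\[
 Gt-G\one=Uy,\quad\|y\|_\infty\le1,\qquad Z(G)\subseteq4Z(G_t)+Z(U).
\]
Let $S'$ consist of $S\setminus R$, the constituents of $G_t$, and the columns of $[U,V]$ with coefficients $(\Lambda_0+2)\one-\Omega\one-(y,0)$. These last coefficients are at least $1$. The sum of $S'$ is
\[
 (S\setminus R)\one+Gt-[U,V]\Omega\one-Uy=S\one=0 .
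\]
Its support consists of the support of $U\cup V$ and at most $q$ members of $R$, and its cost is $\ell^{O(1)}$. Finally,
\[
 Z(S)\subseteq Z(S\setminus R)+Z(G)+\Lambda_0Z(U\cup V)\subseteq(\Lambda_0+6)Z(S').
\]
Since $m=|S|-2d$, the family $(\Lambda_0+6)S'$ satisfies (b) for large $\nu$. This contradiction proves the proposition.
\end{proof}

\subsection*{The theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that the $x_i$ span $\R^d$. Give $\lambda x_i$ the cost $\lambda$, and let $Z_0$ be the zonotope in the statement.

We first reduce the number of points. Take a $\frac14$-net of size at most $9^d$ in the unit sphere of the norm $\sum\lambda_i|\langle x_i,\cdot\rangle|$. By Carath\'eodory's theorem, we may pass to at most $9^d+d+1$ points while preserving the barycentre, the cost, and the values of the norm on the net. The new zonotope contains $\frac23Z_0$. Lemma~\ref{lem:sample}, with $A$ empty and $j=d$, then gives a balanced family $S$ with at most $C_0d^2$ members, of cost at most $C$, and with $Z_0\subseteq Z(S)$.

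Apply Proposition~\ref{prop} repeatedly with $N=\exp\sqrt{\ell\log\ell}$, normalising the cost each time, until at most $2d$ members remain. Alternative (b) occurs at most $1+\log(C_0d^2)/\log N$ times, and (a) occurs at most once. The final balanced family $(t_ix_i)_{i\in\sigma}$ therefore has cost
\[
 \sum t_i\le C\,N^b\,\ell^{\,b(1+C\ell/\log N)}\le\tfrac12f(d).
\]
Every point of its zonotope has the form $\sum\theta_it_ix_i=\sum(1+\theta_i)t_ix_i$ with $|\theta_i|\le1$. Since $0\in\conv\{x_i:i\in\sigma\}$, such a point belongs to $f(d)\conv\{x_i:i\in\sigma\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:helly}]
Choose coordinates in which $z=0$ and $\mathcal E=B^d$. Put $D=\diam_XK$ and $Q=\bigcup K_i^\circ$, so that $K^\circ=\conv Q$.

Each contact point of $B^d$ and $K$ lies on the boundary of some $K_i\supseteq B^d$, and hence belongs to $Q$. John's theorem thus gives a finitely supported centred probability measure $\mu_1$ on $Q$ with $\int|\langle x,y\rangle|\,d\mu_1(x)\ge|y|/d$ for all $y$.

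There is also a finitely supported symmetric probability measure on the dual unit ball of $X$ with $\int|\varphi(y)|\,d\varphi\ge\|y\|/(2\pi_1(X))$. For each of its atoms $\varphi$, the point $\varphi/D$ lies in $K^\circ$. Writing these points as convex combinations of points of $Q$, we obtain a centred probability measure $\mu_2$ on $Q$ with
\[
 \int|\langle x,y\rangle|\,d\mu_2(x)\ge\frac{\|y\|}{2D\pi_1(X)} .
\]
Apply Theorem~\ref{thm:main} to $\mu=(\mu_1+\mu_2)/2$. For each selected point choose an index $i$ such that $K_i^\circ$ contains it, and let $\sigma$ be the set of these indices. Every $y\in K_\sigma$ satisfies $\int|\langle x,y\rangle|\,d\mu(x)\le f(d)$. Hence $|y|\le2d\,f(d)$ and $\|y\|\le4D\pi_1(X)f(d)$.
\end{proof}

\noindent{\em Remark.}
The factor $f(d)$ is a compromise between the loss $N^b$, which is paid once, and the loss $\ell^b$, which is paid whenever the surplus is divided by $N$. Replacing the second loss by a constant would only give $\exp(C\sqrt{\log d})$. To reach Conjecture~\ref{conj} along these lines, one would have to keep the losses in successive steps from accumulating.

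\begin{thebibliography}{99}
\bibitem{AAK} V.~H. Almendra-Hern\'andez, G. Ambrus and M. Kendall, \emph{Quantitative Helly-type theorems via sparse approximation}, arXiv:2108.05745.
\bibitem{BK} I. B\'ar\'any and G. Kalai, \emph{Helly-type problems}, Bull. Amer. Math. Soc. 59 (2022).
\bibitem{BKP} I. B\'ar\'any, M. Katchalski and J. Pach, \emph{Quantitative Helly-type theorems}, Proc. Amer. Math. Soc. 86 (1982).
\bibitem{BSS} \emph{Beyond solution scores: formally verified mathematics from records of unsuccessful AI searches}, arXiv:2612.35106.
\bibitem{B17} S. Brazitikos, \emph{Brascamp--Lieb inequality and quantitative versions of Helly's theorem}, Mathematika 63 (2017).
\bibitem{B17b} S. Brazitikos, \emph{Quantitative Helly-type theorem for the diameter of convex sets}, Discrete Comput. Geom. 57 (2017).
\bibitem{B18} S. Brazitikos, \emph{Polynomial estimates towards a sharp Helly-type theorem for the diameter of convex sets}, Bull. Hellenic Math. Soc. 62 (2018).
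\bibitem{DS} T. Dillon and P. Sober\'on, \emph{A m\'elange of diameter Helly-type theorems}, SIAM J. Discrete Math. 35 (2021).
\bibitem{F} O. Friedland, \emph{Variational sparsification, functional Helly theorems, and distance to the cube}, arXiv:2610.36917.
\bibitem{IN22} G. Ivanov and M. Nasz\'odi, \emph{A quantitative Helly-type theorem: containment in a homothet}, SIAM J. Discrete Math. 36 (2022).
\bibitem{IN24} G. Ivanov and M. Nasz\'odi, \emph{Quantitative Steinitz theorem: a polynomial bound}, arXiv:2212.04308.
\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.
\bibitem{L} D.~R. Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. 63 (1978).
\bibitem{LM} S. Lovett and R. Meka, \emph{Constructive discrepancy minimization by walking on the edges}, SIAM J. Comput. 44 (2015).
\bibitem{N16} M. Nasz\'odi, \emph{Proof of a conjecture of B\'ar\'any, Katchalski and Pach}, Discrete Comput. Geom. 55 (2016).
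\bibitem{RR} V. Reis and T. Rothvoss, \emph{Linear-size $\ell_1$ sparsifiers}, arXiv:2606.28147.
\bibitem{R} T. Rothvoss, \emph{Constructive discrepancy minimization for convex sets}, SIAM J. Comput. 46 (2017).
\bibitem{T} M. Talagrand, \emph{Embedding subspaces of $L_1$ into $\ell_1^N$}, Proc. Amer. Math. Soc. 108 (1990).
\bibitem{TJ} N. Tomczak-Jaegermann, \emph{Banach--Mazur Distances and Finite-Dimensional Operator Ideals}, Longman, 1989.
\end{thebibliography}

\end{document}
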